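\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\lec}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bka}[1]{\langle #1\rangle}
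\newcommand{\wick}{{:}X^2{:}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{The Navier-Stokes equations with space-time white noise\\ in a three dimensional bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct local solutions of the three dimensional Navier-Stokes equations forced by space-time white noise in any smooth bounded domain, with the no-slip boundary condition. Such solutions were previously known on the torus. For every spatial mollifier, the solutions with mollified noise converge without counterterms. The limit need not inherit their boundary condition: it acquires a slip velocity, which we compute in closed form. The slip vanishes for radial mollifiers, and it is the only way in which the limit depends on the mollifier. The proof compares the Green tensor of the domain with those of the whole space and of the tangent half spaces. It uses no commutator estimate.
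\end{abstract}

\tableofcontents

\section{Introduction}

We study a viscous incompressible fluid in a container when the force is white in both space and time. Our aims are to construct local solutions and to determine their boundary values. Throughout, $\Om\subset\R^3$ is a bounded domain with $C^\infty$ boundary, $d(x)$ is the distance from $x\in\Om$ to $\pd\Om$, and $n=\nb d$ is the \emph{inward} unit normal, defined near $\pd\Om$.

\subsection{Background}

Let $\xi$ be an $\R^3$-valued white noise on $\R\times\R^3$. The problem is
\begin{equation}\label{SNS}\tag{SNS}
\pd_tu-\Delta u+\div(u\otimes u)+\nb\pi=\xi,\qquad \div u=0\qquad\text{in }(0,\infty)\times\Om,
\end{equation}
together with
\begin{equation}\label{IBC}
u(0)=u_0,\qquad u=h\quad\text{on }(0,\infty)\times\pd\Om .
\end{equation}
Here $h$ is a smooth tangential vector field on $\pd\Om$. The case of main interest is the no-slip condition $h=0$. Even the solution of the linearized problem has spatial regularity below $-1/2$, so that $u\otimes u$ has no classical meaning.

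We call a real function $\rho\in C_c^\infty(\R^3)$ with $\int\rho=1$ a \emph{mollifier}. Put $\rho_\e=\e^{-3}\rho(\cdot/\e)$ and $\xi_\e=\rho_\e*\xi$, the convolution being in space. Let $\bP$ be the Helmholtz projection of $\Om$, let $\bA=-\bP\Delta$ be the Stokes operator, and let $V_h$ be the stationary Stokes flow with boundary value $h$. Write
\[
G_t=e^{-t\bA}\bP,\qquad K_t=-e^{-t\bA}\bP\div .
\]
The kernel of $G_t$ is the \emph{Green tensor}. With $\xi_\e$ in place of $\xi$, the mild form of \eqref{SNS}, \eqref{IBC} is
\begin{equation}\label{mild}
u(t)=G_tu_0+V_h-G_tV_h+\int_0^tK_{t-s}(u\otimes u)(s)\,ds+\int_0^tG_{t-s}\,\xi_\e(ds).
\end{equation}
For the initial data considered below, Lemma \ref{lemG} and the usual contraction argument give a unique maximal solution $u_\e$ of \eqref{mild} in the class $\sup_{0<t\le T}t^a\norm{u(t)}_{L^\infty}<\infty$, $a<1/2$. To solve \eqref{SNS} is to show that $u_\e$ converges as $\e\to0$ and to understand how the limit depends on $\rho$.

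The periodic problem is well studied. On $\mathbb T^2$, Da Prato and Debussche \cite{DD} subtracted the solution $X$ of the linear equation and used its Wick square. Hairer and Rosati \cite{HR} later proved global existence there without using an invariant measure. In three dimensions no finite number of subtractions is enough, because the product of $X$ with the remainder stays undefined. Zhu and Zhu \cite{ZZ} solved the problem on $\mathbb T^3$, locally in time, both by regularity structures and by the paracontrolled calculus of Gubinelli, Imkeller and Perkowski \cite{GIP}. Hofmanov\'a, Zhu and Zhu \cite{HZZ} constructed infinitely many global solutions on $\mathbb T^3$ by convex integration.

For fluids with no-slip walls, the results that we know assume a noise regular enough for $u\otimes u$ to be a classical product, see e.g.~\cite{GZ,ABL}. Singular equations with boundary conditions were treated by Gerencs\'er and Hairer \cite{GH1,GH2} for the heat operator on an interval, a square and a cube. They discovered that the boundary condition can change in the limit. In particular, the Neumann datum of the KPZ equation is shifted by a finite amount which depends on the mollifier \cite{GH1}.

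Neither \cite{ZZ} nor \cite{GH1,GH2} covers \eqref{SNS} in a domain. The former relies on translation invariance. The latter concerns kernels which are smooth away from their poles. The Green tensor is not such a kernel: because of the pressure, its normal derivatives near the wall are singular as $t\to0_+$ even far from the pole. It is not given by reflection either, as the half space formulas of Kang, Lai, Lai and Tsai \cite{KLLT} show. A further difficulty is that, after its bulk value is subtracted, the Reynolds stress $\E[X\otimes X]$ is only $O(1/d)$, which is not an integrable bound.

\subsection{Results}

Let $\hat\rho(k)=\int\rho(x)e^{-ik\cdot x}dx$. For $x\in\pd\Om$ and $k\in\R^3$, put $k_n=k\cdot n(x)$ and $k_\parallel=k-k_nn(x)$. We define the \emph{slip velocity} of $\rho$ by
\begin{equation}\label{slip}
g_\rho(x)=\frac{3}{16\pi^3}\ \mathrm{p.v.}\!\int_{\R^3}|\hat\rho(k)|^2\,\frac{k_n\,|k_\parallel|\,k_\parallel}{|k|^6}\,dk .
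\end{equation}
The kernel is homogeneous of degree $-3$ and has mean zero on spheres. Hence we may subtract $e^{-|k|^2}$ from $|\hat\rho|^2$, which makes the integral absolutely convergent. It follows that $g_\rho$ is a smooth tangential field, that $g_{\rho_\la}=g_\rho$ for $\la>0$, and that $g_\rho=0$ if $\rho$ is radial.

Our main result is the following. The H\"older-Besov spaces $\cC^s$, with norms $\norm{\cdot}_s$, are recalled in \S\ref{S2.1}.

\begin{thm}[Local well-posedness]\label{thm1}
Let $1/2<\eta<1$ and $u_0\in\cC^{-\eta}$. For every smooth tangential field $b$ on $\pd\Om$ there are a random time $T^b\in(0,\infty]$ and a random field $u^b\in\bigcap_{\ka>0}C((0,T^b);\cC^{-1/2-\ka})$ with the following properties.

\textup{(a)} Let $\rho$ be any mollifier, and let $u_\e$ solve \eqref{mild} with $h=b-g_\rho$. For every $\ka>0$ there is $\theta>0$ such that, for all $0<t_0<t_1<\infty$,
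\begin{equation}\label{conv}
\lim_{\e\to0}\PP\Big(t_1<T^b\ \text{ and }\sup_{t_0\le t\le t_1}\norm{u_\e(t)-u^b(t)}_{-1/2-\ka}>\e^\theta\Big)=0 .
\end{equation}
The supremum is taken to be infinite if $u_\e$ does not exist up to time $t_1$.

\textup{(b)} If $T^b<\infty$, then $\limsup_{t\uparrow T^b}\norm{u^b(t)}_{-\eta}=\infty$.

\textup{(c)} As $t\to0_+$, $\bka{u^b(t),\psi}\to\bka{u_0,\psi}$ for all divergence free $\psi\in C_c^\infty(\Om;\R^3)$.
\end{thm}

\emph{Comments on Theorem \ref{thm1}:}
\begin{enumerate}
\item Take $h=0$. The no-slip approximations then converge for every $\rho$, and all radial mollifiers give the same limit $u^0$. This is the no-slip solution of \eqref{SNS}. No counterterm is added, in the interior or on the boundary.
\item The restriction $\eta<1$ is the same as on the torus \cite{ZZ}. It allows all solenoidal $u_0\in L^p(\Om)$ with $p>3$.
\item The field $u^b$ is built from the fixed point of the system \eqref{system}, which depends on $u_0$ in a locally Lipschitz way. We make no claim about global existence.
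\end{enumerate}

Although $u^b(t)$ is only a distribution, it has a boundary value in an averaged sense.

\begin{thm}[Boundary values]\label{thm2}
Let $t>0$, $\phi\in C^\infty(\overline\Om;\R^3)$, and $\chi\in C_c^\infty(0,\infty)$ with $\int\chi=1$. On the event $\{t<T^b\}$,
\[
\lim_{\la\to0_+}\big\langle u^b(t),\ \la^{-1}\chi(d/\la)\,\phi\big\rangle=\int_{\pd\Om}b\cdot\phi\,dS\qquad\text{in probability}.
\]
\end{thm}

Thus the approximations have boundary value $h$, while their limit has boundary value $h+g_\rho$. The correction is present as soon as a radial mollifier is stretched in one direction.

\begin{prop}[Nonzero slip]\label{prop3}
Let $e$ be a unit vector, $s>0$, and let $B$ be a matrix with $|Bk|^2=|k|^2+s(e\cdot k)^2$. Let $\hat\rho(k)=\hat\varrho(Bk)$ with a radial mollifier $\varrho$. Then $g_\rho(x)\ne0$ at every $x\in\pd\Om$ where $e$ is neither tangent nor normal to $\pd\Om$.
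\end{prop}

This is a counterpart for fluids of the boundary renormalization in \cite{GH1}. The mechanism is that of Rayleigh's acoustic streaming \cite{Ra}: the Reynolds stress of a thin layer drives the outer flow as if the wall were moving.

\subsection{Main ideas and the plan of the proof}

We use a paracontrolled ansatz \cite{GIP}, written as a system as in Mourrat and Weber \cite{MW}. Following Gubinelli, Koch and Oh \cite{GKO}, we treat the undefined product as a random linear operator and include that operator among the data.

The main observation is that this operator and the quartic stochastic terms are only logarithmically singular. They are $O(\e^{-\ka})$ in $L^\infty$ for every $\ka>0$. By interpolation, it is then enough to show that they converge at some power rate \emph{against smooth test functions}. To do so we cut the Duhamel integral at a small time lag $\tau$. Lags larger than $\tau$ give classical products, and we show that lags smaller than $\tau$ contribute a positive power of $\tau$. Hence we never commute the Stokes semigroup with a paraproduct.

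Most terms are handled by $L^p$ bounds of the Green tensor. The exceptions are four Wick contractions, which require cancellation. For three of them the cancellation takes place in the interior, and we obtain it by comparison with the Oseen tensor. The fourth is the Reynolds stress. For it we compare with the Green tensor of the tangent half space, using the pointwise estimates of \cite{KLLT}. An exact computation in the half space then gives \eqref{slip}.

Sect.~\ref{S2} collects the linear estimates, and Sect.~\ref{S3} contains the two comparisons. In Sect.~\ref{S4} we study the Reynolds stress and prove Proposition \ref{prop3}. In Sect.~\ref{S5} we show that the stochastic terms converge. In Sect.~\ref{S6} we solve the fixed point problem and prove Theorems \ref{thm1} and \ref{thm2}.

\medskip
\emph{Notation.} Functions on $\Om$ are extended by zero, and $0<\e\le1/2$. An estimate containing $\ka$ holds for every small $\ka>0$, with a constant depending on $\ka$. The positive numbers $c,\theta$ (small) and $\nu$ (large) may change from line to line. Constants in $\lec$ are independent of $\e$. We put $(\nb\psi)_{ij}=\pd_j\psi_i$. For vector fields, $fg=\frac12(f\otimes g+g\otimes f)$ and $f^2=f\otimes f$. Indices are suppressed when only sizes and parities matter.
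\[
\begin{array}{lccc}
&\Om&\R^3&\text{half space }H\\
\text{Green tensor}&G_t&S_t&G^H_t\\
\text{its gradient in the second variable}&K_t&\bar K_t&\\
\text{covariance of the linear solution}&C_t&\bar C_t&C^H_t
\end{array}
\]

\section{Preliminaries, H\"older spaces and Green tensors}\label{S2}

In this section we fix the function spaces and state the linear estimates that we take from the literature.

\subsection{H\"older spaces}\label{S2.1}
Place $\overline\Om$ inside an open cube, and identify the cube with a torus $\mathbb T$. Let $\Delta_j$, $j\ge-1$, be the Littlewood-Paley blocks on $\mathbb T$, and let $\cC^s$ be the space with norm $\norm f_s=\sup_j2^{js}\norm{\Delta_jf}_{L^\infty}$. In Bony's decomposition $fg=f\prec g+f\circ g+f\succ g$, the factor $f$ carries the higher frequency in $f\succ g=g\prec f$. We have (\cite[Chapter 2]{BCD}, \cite{GIP})
\begin{equation}\label{Bony}
\begin{gathered}
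\norm{f\succ g}_s\lec\norm f_s\norm g_{L^\infty},\qquad
\norm{f\succ g}_{s+r}\lec\norm f_s\norm g_r\quad(r<0),\\
\norm{f\circ g}_{s+r}\lec\norm f_s\norm g_r\quad(s+r>0).
\end{gathered}
\end{equation}

The zero extension of $\ph\in W^{1,1}(\Om)$ has bounded variation. Therefore $\norm{\Delta_j\ph}_{L^1}$ and $\int_{d<2^{-j}}|\ph|$ are both $\lec\min(\norm\ph_{L^1},2^{-j}\norm\ph_{W^{1,1}(\Om)})$. Summing in $j$ gives, for $0<\beta<1$,
\begin{gather}
|\bka{f,\ph}|\lec\norm f_{-\beta}\norm\ph_{L^1}^{1-\beta}\norm\ph_{W^{1,1}(\Om)}^\beta,\label{pair}\\
\int_\Om\frac{|\ph|}{d^\beta}\lec\norm\ph_{L^1}^{1-\beta}\norm\ph_{W^{1,1}(\Om)}^\beta,\qquad
\int_\Om\frac{|\ph|}{d+\e}\lec|\log\e|\,\norm\ph_{W^{1,1}(\Om)}.\label{layer}
\end{gather}
Here $\bka{f,\ph}=\sum_j\bka{\Delta_jf,\ph}$, and $\ph$ need not vanish on $\pd\Om$. Writing $H^{-1}$ for the dual of $H^1_0(\Om)$, we get from \eqref{pair}
\begin{equation}\label{Hminus}
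\norm{f\ph}_{H^{-1}}\lec\norm f_{-3/5}\norm\ph_{L^2}^{2/5}\norm\ph_{H^1(\Om)}^{3/5}.
\end{equation}

\subsection{Green tensor of the domain}
Let $1<p<\infty$. The projection $\bP$ is bounded on $L^p(\Om)$, and $e^{-t\bA}$ is an exponentially decaying analytic semigroup on its range $L^p_\sigma(\Om)$, see \cite{Gi}. Moreover $\norm v_{W^{k+2,p}}\lec\norm{\bA v}_{W^{k,p}}$, see \cite[Theorem IV.6.1]{Ga}. Thus
\begin{equation}\label{semigroup}
\norm{\pd_t^mG_tf}_{W^{k,p}(\Om)}\lec t^{-m-k/2}e^{-ct}\norm f_{L^p},\qquad k,m\ge0 .
\end{equation}
The kernel $G_t(x,y)=G_t(y,x)^{\mathsf T}$ is smooth on $\overline\Om\times\overline\Om$. In each variable it is divergence free and vanishes on $\pd\Om$. The precise definition of $K_t$ is $\bka{K_tF,\ph}=\bka{F,\nb G_t\ph}$. Its kernel is $K_t(x,y)=\nb_yG_t(x,y)$, and
\begin{equation}\label{meanzero}
\int_\Om K_t(x,y)\,dy=0 .
\end{equation}

\begin{lem}\label{lemG}
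Let $k,l,m\ge0$ and $1<q\le\infty$. Then
\begin{equation}\label{kernel}
\sup_{x\in\Om}\norm{\pd_t^m\nb_x^k\nb_y^lG_t(x,\cdot)}_{L^q(\Om)}\lec t^{-m-\frac{k+l}2-\frac32(1-\frac1q)}e^{-ct}.
\end{equation}
For $q=1$ this holds with an extra factor $t^{-\ka}$. For $0<\beta<1$ and $0\le\gamma\le1$,
\begin{equation}\label{Schauder}
\norm{\pd_t^mG_t}_{\cC^{-\beta}\to\cC^\gamma}+\sqrt t\,\norm{\pd_t^mK_t}_{\cC^{-\beta}\to\cC^\gamma}\lec t^{-m-\frac{\beta+\gamma}2-\ka}e^{-ct},
\end{equation}
where $\cC^0$ may be replaced by $L^\infty$. Also $\norm{\nb G_tf}_{L^\infty}\lec t^{-\frac{1+\beta}2-\ka}\norm f_{-\beta}$.
\end{lem}

\begin{proof}
By \eqref{semigroup} and the Gagliardo-Nirenberg inequality, $\pd_t^m\nb^kG_t$ maps $L^p$ to $L^r(\Om)$, $p\le r\le\infty$, with norm $\lec t^{-m-\frac k2-\frac32(\frac1p-\frac1r)}e^{-ct}$. Taking $r=\infty$ and using duality, we get \eqref{kernel} for $l=0$ and $q<\infty$. The other cases follow from $G_t=G_{t/2}G_{t/2}$ and symmetry. For $q=1$ use H\"older's inequality and an exponent close to $1$.

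By \eqref{pair} and the case $q=1$, we obtain the sup bounds for $\pd_t^mG_tf$, $\pd_t^mK_tf$ and their gradients in $\Om$. These fields vanish on $\pd\Om$, so their zero extensions are Lipschitz. Interpolation gives \eqref{Schauder}.
\end{proof}

In particular, the integrals of $|K_t(x,y)|$ in $x$ and in $y$ are both $\lec t^{-1/2-\ka}e^{-ct}$.

\subsection{Oseen tensor and Green tensor of the half space}
Let $S_t(x-y)$ be the Oseen tensor, that is, the Green tensor of $\R^3$. It is even, the convolution with it is bounded on $L^p(\R^3)$ for $1<p<\infty$ uniformly in $t$, and
\begin{equation}\label{Oseen}
|\nb^kS_t(x)|\lec(|x|^2+t)^{-(3+k)/2},
\end{equation}
see e.g.~\cite[\S2.2]{KLLT}. Put $\bar K_t(x-y)=\nb_yS_t(x-y)$.

For a half space $H$, let $G_t^H(x,y)$ be the kernel of $e^{-t\bA_H}\bP_H$, extended by zero outside $H\times H$. It is symmetric, and
\begin{equation}\label{half}
|G^H_t(x,y)|+\sqrt t\,|\nb_{x,y}G_t^H(x,y)|+t\,|\pd_tG_t^H(x,y)|\lec(|x-y|^2+t)^{-3/2}.
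\end{equation}
These facts are contained in \cite[Proposition 1.4 and Theorem 1.5]{KLLT}. It matters that \eqref{half} concerns the kernel acting on all vector fields, since our forces are not solenoidal.

\section{Comparison of Green tensors}\label{S3}

In this section we compare $G_t$ first with $S_t$, and then with $G_t^H$. The first comparison uses Serrin's vorticity argument for interior regularity \cite{Se}.

\begin{lem}[Interior comparison]\label{lemInt}
Let $E_t(x,y)=G_t(x,y)-S_t(x-y)$. For $x\in\Om$, $t>0$, $k=0,1$ and $1<q<\infty$,
\begin{equation}\label{int}
\norm{\nb_x^kE_t(x,\cdot)}_{L^q(\R^3)}\lec(d(x)+\sqrt t)^{-k-3(1-1/q)}.
\end{equation}
For $q=2$ the same holds when $\Om$ is replaced by a half space. Moreover, for $0<t\le1$,
\begin{equation}\label{Kdiff}
\iint_{\{x\in\Om\ \mathrm{or}\ y\in\Om\}}|K_t(x,y)-\bar K_t(x-y)|\,dx\,dy\lec t^{-\ka}.
\end{equation}
\end{lem}

\begin{proof}
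Let $f\in L^p(\R^3)$ with $1/p+1/q=1$, and let $w=G_tf-S_t*f$. Then $\norm{w(t)}_{L^p}\lec\norm f_{L^p}$. As $t\to0_+$, the two terms converge in $L^p$ to Helmholtz projections of $f$, and these have the same curl in $\Om$. Hence $\omega=\curl w$, extended by zero to $t\le0$, solves the heat equation in $\R\times\Om$. Also $-\Delta w=\curl\omega$ in $\Om$.

Rescale so that $d(x)=1$. Interior estimates for the heat equation bound all spatial derivatives of $\omega(t)$ in $B_{1/2}(x)$ by $\sup_s\norm{w(s)}_{L^p(B_1(x))}$. Interior elliptic estimates then bound $\nb^kw(t,x)$ by the same quantity. Scaling back,
\[
|\nb^kw(t,x)|\lec d(x)^{-k-3/p}\norm f_{L^p}.
\]
By duality this is \eqref{int} for $t\le d(x)^2$. For larger $t$, estimate the two terms of $E_t$ separately. The proof in a half space is the same.

By symmetry and \eqref{int} with $q$ close to $1$, the part of \eqref{Kdiff} over $\Om\times\Om$ is $\lec\int_\Om(d+\sqrt t)^{-1-\ka}$. If only one of $x,y$ is in $\Om$, then $K_t=0$, and by \eqref{Oseen} this part is $\lec\int_\Om(d+\sqrt t)^{-1}$. Both integrals are $\lec t^{-\ka}$.
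\end{proof}

For $x\in\Om$ near the boundary, let $H_x$ be the half space which contains $x$ and is bounded by the tangent plane at the boundary point nearest to $x$.

\begin{prop}[Boundary comparison]\label{propBd}
There is $r_0=r_0(\Om)>0$ such that, for $d(x)\le r_0$ and $t>0$,
\begin{equation}\label{bd}
\norm{G_t(x,\cdot)-G_t^{H_x}(x,\cdot)}_{L^2(\R^3)}\lec\min\big(t^{-1/2},\,d(x)^{-3/2}\big).
\end{equation}
\end{prop}

Each of the two kernels alone has the bound $t^{-3/4}$.

\begin{proof}
The bound $d^{-3/2}$ follows from Lemma \ref{lemInt}, and the bound $t^{-1/2}$ is clear for $t\ge1$. Let $t\le1$.

\emph{Step 1. Flattening.} Choose coordinates in which $H=H_x=\{y_3>0\}$ and $x=d(x)e_3$. For small $r_0$, the domain is given in $B_{16r_0}$ by $y_3>\zeta(y')$, where $y'=(y_1,y_2)$, $\nb\zeta(0)=0$ and $|\zeta(y')|\le|y'|/4$. The map $\Phi(y)=(y',y_3+\zeta(y'))$ preserves volume, so $\Phi_*U=(\nb\Phi\,U)\circ\Phi^{-1}$ is divergence free when $U$ is. With $\ell(y)=|y-x|$ we have $\Phi(x)=x$ and $|\nb\Phi-\mathrm{Id}|\lec|y'|\le\ell$.

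Let $\chi\in C_c^\infty(B_{8r_0})$ equal $1$ near $\overline{B}_{4r_0}$. Let $\mathcal B$ be the Bogovskii operator of the half annulus $H\cap B_{8r_0}\setminus\overline B_{4r_0}$. On functions of mean zero it is a right inverse of $\div$, and it maps $L^2$ to $H^1_0$ and $H^1_0$ to $H^2_0$, see \cite[\S III.3]{Ga}. Put
\[
\Lambda U=\chi U-\mathcal B(U\cdot\nb\chi),\qquad T=\Phi_*\Lambda,\qquad T'=\Lambda\Phi_*^{-1}.
\]
Then $T:L^2_\sigma(H)\to L^2_\sigma(\Om)$ and $T':L^2_\sigma(\Om)\to L^2_\sigma(H)$ are bounded. They are also bounded on the solenoidal subspaces of $H^1_0$ and $H^2\cap H^1_0$, and $T'v(x)=v(x)$. Define
\[
e_0(U,v)=\bka{TU,v}-\bka{U,T'v},\qquad e_1(U,v)=\bka{\nb TU,\nb v}-\bka{\nb U,\nb T'v}.
\]
Change variables by $\Phi$, and let $v^*=\Phi_*^{-1}v$. In $B_{4r_0}$ the integrand of $e_0$ is $O(\ell|U||v^*|)$, and that of $e_1$ is $O\big((\ell|\nb U|+|U|)(|\nb v^*|+|v^*|/\ell)\big)$. Outside $B_{4r_0}$ we have $\ell\ge3r_0$ and estimate each term separately. By Hardy's inequality for $v^*/\ell$ and Poincar\'e's inequality,
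\begin{equation}\label{e01}
|e_0(U,v)|\lec\norm{\ell U}_{L^2}\norm v_{L^2},\qquad
|e_1(U,v)|\lec\big(\norm{\ell\nb U}_{L^2}+\norm U_{L^2}\big)\norm{\nb v}_{L^2}.
\end{equation}

\emph{Step 2. Duality.} Let $e$ be a unit vector and $U(s)=G_s^H(\cdot,x)e$. By \eqref{half},
\[
\norm{\ell U}_{L^2}\lec s^{-1/4},\qquad\norm{\ell\nb U}_{L^2}+\norm U_{L^2}\lec s^{-3/4},\qquad\norm{\ell\,\pd_sU}_{L^2}\lec s^{-5/4}.
\]
Let $\norm f_{L^2}=1$ and $v(s)=G_{t-s}f$, so that $\pd_sv=\bA v$. The equations of $U$ and $v$ give
\[
\frac{d}{ds}\bka{U,T'v}=e_1(U,v)-e_0(U,\bA v),\qquad
\frac{d}{ds}\bka{TU,v}=e_1(U,v)+e_0(\pd_sU,v).
\]
Near $s=0$, the field $T'v(s)$ is continuous in $s$ with values in $D(\bA_H)\subset H^2$. Hence
\[
\bka{U,T'v}(s)=e\cdot\big(e^{-s\bA_H}T'v(s)\big)(x)\to e\cdot G_tf(x)\qquad\text{as }s\to0_+.
\]
Also $\bka{TU,v}(s)\to\bka{TU(t),f}$ as $s\uparrow t$. Integrate the first identity over $(0,t/2)$ and the second over $(t/2,t)$. At $s=t/2$ the two pairings differ by $e_0(U,v)$. By \eqref{e01},
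\[
|\bka{TU(t)-G_t(\cdot,x)e,f}|\lec\int_0^t\frac{ds}{s^{3/4}(t-s)^{1/2}}+\int_0^{t/2}\frac{ds}{s^{1/4}\,t}+\int_{t/2}^t\frac{ds}{s^{5/4}}+t^{-1/4}\lec t^{-1/4}.
\]

\emph{Step 3.} It remains to compare $TU(t)$ with $U(t)$. Outside $B_{3r_0}$ both have bounded $L^2$ norms. In $B_{3r_0}$ we have $TU=\Phi_*U$, and $|\Phi^{-1}(y)-y|\le\min(C\ell^2,\ell/4)$. The zero extension of $U$ is Lipschitz, so \eqref{half} gives
\[
|TU(t)-U(t)|\lec(\ell+\ell^2t^{-1/2})(\ell^2+t)^{-3/2}\lec t^{-1/2}\ell^{-1}.
\]
Since $\ell^{-1}$ is locally square integrable, \eqref{bd} follows.
\end{proof}

\section{The Reynolds stress and the slip velocity}\label{S4}

In this section we study the covariance of the stationary Gaussian field
\[
X(t)=\int_{-\infty}^tG_{t-s}\,\xi_\e(ds),
\]
and the mean flow driven by it. From now on we fix two pairs $(\rho,h)$ and $(\tilde\rho,\tilde h)$ with
\begin{equation}\label{same}
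h+g_\rho=\tilde h+g_{\tilde\rho}.
\end{equation}
If $F$ is built from $(\rho_\e,h)$, then $\tilde F$ is the same object built from $(\tilde\rho_\e,\tilde h)$ and the same noise, and $\de F=F-\tilde F$. All constants are uniform when $\rho$ and $\tilde\rho$ vary in a bounded subset of $C_c^\infty(\R^3)$.

\subsection{Estimates of the covariance}
Let $\check\rho(x)=\rho(-x)$ and $q_\e=\rho_\e*\check\rho_\e$, an even function. Put $C_t(x,y)=\E[X(t,x)\otimes X(0,y)]$ for $t\in\R$. For $t\ge0$,
\begin{equation}\label{cov}
C_t(x,y)=\int_0^\infty\bka{G_{t+s}(x,\cdot),\,q_\e*G_s(y,\cdot)}\,ds,
\end{equation}
where rows are paired with rows. The same formula with $S$ or $G^H$ in place of $G$ defines $\bar C_t(x-y)$ and $C_t^H(x,y)$. The function $\bar C_t$ is even in space. The \emph{excess Reynolds stresses} are
\[
N(x)=C_0(x,x)-\bar C_0(0),\qquad N^H(x)=C_0^H(x,x)-\bar C_0(0).
\]

\begin{lem}\label{lemC}
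For $x,y\in\Om$ and $t\in\R$,
\begin{gather}
|C_t(x,y)|+\norm{\bar C_t}_{L^\infty(\R^3)}\lec(|t|+\e^2)^{-1/2},\label{C1}\\
|C_t(x,y)-\bar C_t(x-y)|\lec(|t|+\e^2)^{-1/4}\big(d(x)^{-1/2}+d(y)^{-1/2}\big),\label{C2}\\
|N|\lec(d+\e)^{-1},\qquad|\de N|\lec\e^{1/2}(d+\e)^{-3/2}.\label{C3}
\end{gather}
The same bounds hold in a half space. If $d(x)\le r_0$, then
\begin{equation}\label{C4}
|N(x)-N^{H_x}(x)|\lec d(x)^{-3/4}.
\end{equation}
\end{lem}

\begin{proof}
We may assume $t\ge0$. Young's inequality and the $L^2$ and $L^{6/5}$ bounds of the kernel give
\[
\norm{\check\rho_\e*G_s(x,\cdot)}_{L^2}\lec\min(s^{-3/4},\e^{-1}s^{-1/4}),
\]
and likewise for $S$ and $G^H$. Inserting this in \eqref{cov} proves \eqref{C1}.

Next replace the two factors $G$ in \eqref{cov} by $S$, one at a time. By \eqref{int}, each error is at most $\int_0^\infty(d+\sqrt s)^{-3/2}s^{-3/4}ds\lec d^{-1}$, with $d=d(x)$ or $d=d(y)$. Together with \eqref{C1}, this gives \eqref{C2} and the bound of $N$.

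For $\de N$ we do the same with $\de q_\e$ in place of $q_\e$. As $\int\de q_\e=0$, we have $\norm{\de q_\e*f}_{L^2}\lec\min(\norm f_{L^2},\e\norm{\nb f}_{L^2})$. Thus
\[
|\de N|\lec d^{-3/2}\int_0^\infty\min(s^{-3/4},\e s^{-5/4})\,ds\lec\e^{1/2}d^{-3/2}.
\]
For $d\le\e$ use the bound of $N$ instead. Finally, by \eqref{bd} the left side of \eqref{C4} is at most $\int_0^\infty\min(s^{-1/2},d^{-3/2})s^{-3/4}ds\lec d^{-3/4}$.
\end{proof}

\subsection{Formula for the slip velocity}

\begin{prop}\label{propH}
Let $x\in\pd\Om$ and $H=\{y:(y-x)\cdot n(x)>0\}$. The tangential part of
\[
\int_0^\infty\de N^H(x+zn)\,n\,dz
\]
equals $g_\rho(x)-g_{\tilde\rho}(x)$.
\end{prop}

\begin{proof}
We may take $x=0$, $n=e_3$ and, by scaling, $\e=1$.

\emph{Step 1. Plane waves.} Let $k=(k',k_3)$ with $r=|k'|>0$, let $\Re\la\ge0$, and put $m=\sqrt{r^2+\la}$, so that $\Re m\ge r$. We solve the Stokes resolvent problem with parameter $\la$ in $H$ for the force $fe^{ik\cdot y}$, where $f$ runs through an orthonormal basis. Write $z=y_3$ and $e=(k'/r,0)$.

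For $f=k/|k|$ the force is a gradient, and the velocity is zero. For $f=e_3\times e$ the velocity is $(e^{ik_3z}-e^{-mz})e^{ik'\cdot y'}f/(\la+|k|^2)$, which has no third component. For $f=(k_3e-re_3)/|k|$ it is
\[
\frac{-i\,e^{ik'\cdot y'}}{|k|(\la+|k|^2)}\,\big(\psi'(z)\,e-ir\psi(z)\,e_3\big),\qquad\psi=e^{ik_3z}-\phi,
\]
where
\begin{equation}\label{phi}
\phi'+r\phi=(r+ik_3)e^{-mz},\qquad\phi(0)=1 .
\end{equation}
Indeed, $(\pd_z^2-r^2)(\pd_z^2-m^2)\phi=0$ and $\psi(0)=\psi'(0)=0$. Omitting $\phi$ gives the whole space solution.

Superpose these solutions over compact sets of $k$ avoiding $\{k'=0\}$. Uniqueness for the resolvent problem in $L^2$ shows that their values at $ze_3$ give the transform of $G^H_t(ze_3,y)$, Fourier in $y$ and Laplace in $t$. We now apply Plancherel's theorem in $y$ and in time to \eqref{cov}. Only the third force contributes to the entries $(1,3)$ and $(2,3)$. These entries are real, and $\Re(\psi'\,\overline{-ir\psi})=-r\Im(\psi'\bar\psi)$. Hence the vector in question is
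\begin{equation}\label{Planch}
-\frac1{(2\pi)^3}\int_{\R^3}\de|\hat\rho|^2(k)\,\frac{r\,e}{|k|^2}\left(\frac1{2\pi}\int_\R\frac{D(k,\omega)}{\omega^2+|k|^4}\,d\omega\right)dk,
\end{equation}
where, with $\la=i\omega$,
\[
D(k,\omega)=\int_0^\infty\big(\Im(\psi'\bar\psi)-k_3\big)\,dz .
\]
To justify the order of integration, note that \eqref{phi} gives $|\phi|\le(1+|k|z)e^{-rz}$ and $|\phi'|\lec|k|(1+rz)e^{-rz}$. So the integrand of $D$ has $L^1$ norm $\lec|k|^2/r^2$. After integration in $\omega$ we are left with $\big|\de|\hat\rho|^2\big|\,r^{-1}|k|^{-2}$. This is integrable, because $\de|\hat\rho|^2$ is a Schwartz function vanishing at $0$.

\emph{Step 2. The integral in $z$.} By \eqref{phi}, the Laplace transform of $\phi$ is
\[
\mathcal L(s)=\frac1{s+r}\Big(1+\frac{r+ik_3}{s+m}\Big),\qquad\text{and so}\qquad\mathcal L(ik_3)=\frac1{r+ik_3}+\frac1{m+ik_3}.
\]
The two cross terms in $\psi'\bar\psi$ have the integrals $-ik_3\overline{\mathcal L(ik_3)}$ and $1-ik_3\mathcal L(ik_3)$. They contribute $-2k_3\Re\mathcal L(ik_3)$ to $D$. Using \eqref{phi} again, the remaining term is
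\[
\Im\int_0^\infty\phi'\bar\phi\,dz=\Im\big[(r+ik_3)\overline{\mathcal L(\bar m)}\big]
=k_3\Re\frac1{m+r}+\Big(r+\frac{|k|^2}{2\Re m}\Big)\Im\frac1{m+r}.
\]
The last summand is odd in $\omega$. Therefore, in \eqref{Planch} we may replace $D$ by $k_3\Re F(i\omega)$, where
\[
F(\la)=\frac1{m+r}-\frac2{r+ik_3}-\frac2{m+ik_3}.
\]

\emph{Step 3. The integral in $\omega$.} The function $F$ is bounded and holomorphic in $\Re\la\ge0$. By Poisson's formula for the half plane, the bracket in \eqref{Planch} equals $k_3\Re F(|k|^2)/(2|k|^2)$. At $\la=|k|^2$ the number $m$ is real, $m^2-r^2=|k|^2$, and $m^2+k_3^2=2|k|^2$. Thus
\[
\Re F(|k|^2)=\frac{m-r}{|k|^2}-\frac{2r}{|k|^2}-\frac m{|k|^2}=-\frac{3r}{|k|^2}.
\]
So \eqref{Planch} equals $\frac3{16\pi^3}\int\de|\hat\rho|^2\,k_3r^2|k|^{-6}e\,dk$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Subtract $g_\varrho=0$ from \eqref{slip} and use polar coordinates. By Frullani's formula, $\int_0^\infty(|\hat\varrho(rB\omega)|^2-|\hat\varrho(r\omega)|^2)\frac{dr}r=-\log|B\omega|$ for $|\omega|=1$. Hence
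\[
(e\cdot n)\,(e\cdot g_\rho)=-\frac3{32\pi^3}\int_{\mathbb S^2}\log\big(1+s(\alpha_1+\alpha_2)^2\big)\,\alpha_1\alpha_2\,|\omega_\parallel|\,d\omega,
\]
with $\alpha_1=(e\cdot n)\omega_n$ and $\alpha_2=e\cdot\omega_\parallel$. Average the integrand with its reflection under $\omega_n\mapsto-\omega_n$. The result is positive wherever $\alpha_1\alpha_2\neq0$, since $(\alpha_1+\alpha_2)^2-(\alpha_1-\alpha_2)^2=4\alpha_1\alpha_2$. By the assumption on $e$, this holds almost everywhere.
\end{proof}

\subsection{The mean flow}
Call $\psi\in C^\infty(\overline\Om;\R^3)$ \emph{admissible} if $\div\psi=0$ and $\psi|_{\pd\Om}=0$. On the boundary, an admissible field satisfies $\nb\psi=\pd_n\psi\otimes n$ with $\pd_n\psi$ tangential. The rows of $\nb_x^kG_t(x,\cdot)$ are admissible. Green's formula gives $\bka{V_h,\bA\psi}=\int_{\pd\Om}h\cdot\pd_n\psi\,dS$, and so $K_t(h\otimes n\,dS)=\bA G_tV_h$. Define a measure on $\overline\Om$ and the \emph{mean flow} by
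\begin{equation}\label{Vdef}
\mu=N\,dx+h\otimes n\,dS,\qquad V=\int_0^\infty K_t\mu\,dt=V_h+\int_0^\infty K_tN\,dt .
\end{equation}
By \eqref{C3}, $\mu$ has total variation $\lec|\log\e|$. Hence, by \eqref{kernel}, $V_\tau=\int_0^\tau K_t\mu\,dt$ satisfies
\begin{equation}\label{Vtau}
\norm{V_\tau}_{L^{6/5}}\lec|\log\e|\,\tau^{1/4}.
\end{equation}

\begin{prop}\label{propV}
\textup{(a)} $\norm V_{L^\infty}\lec\e^{-\ka}$.

\textup{(b)} $|\bka{\de\mu,\nb\psi}|\lec\e^{1/6}\norm\psi_{C^2(\overline\Om)}$ for all admissible $\psi$.

\textup{(c)} If $\rho$ is radial, then $\norm{V-V_h}_{1/5}\lec1$.
\end{prop}

\begin{proof}
(a) By \eqref{C3}, \eqref{layer} and \eqref{kernel},
\[
\norm{K_tN}_{L^\infty}\lec t^{-\ka}e^{-ct}\min\big(\e^{-1}t^{-1/2},\,|\log\e|\,t^{-1}\big).
\]
Integrate in $t$ and rename $\ka$.

(b) Let $\norm\psi_{C^2}\le1$ and $\la=r_0\e^{2/3}$. By \eqref{C3}, the region $d>\la$ contributes $O((\e/\la)^{1/2})$ to $\int_\Om\de N:\nb\psi$. In the region $d<\la$ we replace $\de N(x)$ by $\de N^{H_x}(x)$, with an error $O(\la^{1/4})$ by \eqref{C4}. In normal coordinates we then replace $\nb\psi$ and the Jacobian by their boundary values. This costs $O(\la)$, since $|\de N^H|$ has a bounded integral along the normal. Extending the normal integral to $(0,\infty)$ costs $O((\e/\la)^{1/2})$. By Proposition \ref{propH},
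\[
\int_\Om\de N:\nb\psi\,dx=\int_{\pd\Om}(g_\rho-g_{\tilde\rho})\cdot\pd_n\psi\,dS+O(\e^{1/6}).
\]
By \eqref{same}, the main term cancels $\int_{\pd\Om}\de h\cdot\pd_n\psi\,dS$.

(c) For radial $\rho$, the matrix $N^{H_x}(x)$ is invariant under all orthogonal maps fixing $n$. By \eqref{C3} and \eqref{C4},
\[
N=\alpha_1(d)\,\mathrm{Id}+\alpha_2(d)\,n\otimes n+O(d^{-3/4})\quad\text{in }\Om,
\]
where $\alpha_1,\alpha_2$ are supported in $[0,r_0]$ and $|\alpha_i(d)|\lec(d+\e)^{-1}$. Let $\psi$ be admissible. Then $\mathrm{Id}:\nb\psi=0$. For smooth $\alpha$ we have $\div(\alpha(d)\,n\otimes n)=\nb(\alpha(d))+\alpha(d)(\Delta d)\,n$, and gradients are orthogonal to $\psi$. By approximation,
\[
\Big|\int_\Om\alpha_2(d)\,n\otimes n:\nb\psi\Big|=\Big|\int_\Om\alpha_2(d)(\Delta d)\,n\cdot\psi\Big|\lec\int_{d<r_0}\frac{|\psi|}d\lec\int_\Om d^{-3/4}|\nb\psi|.
\]
In the last step we wrote $\psi$ as the integral of its normal derivative. Thus $|\bka{N,\nb\psi}|\lec\int d^{-3/4}|\nb\psi|$. By \eqref{layer} and \eqref{kernel}, $\norm{\nb^kK_tN}_{L^\infty}\lec t^{-7/8-k/2-\ka}e^{-ct}$ for $k=0,1$. Hence $\norm{K_tN}_{1/5}\lec t^{-39/40-\ka}e^{-ct}$, which is integrable.
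\end{proof}

\section{Convergence of the stochastic terms}\label{S5}

In this section we construct the data of the fixed point problem. Let
\[
I_\tau F(t)=\int_0^\tau K_sF(t-s)\,ds,\qquad I=I_\infty,\qquad\wick=X^2-\E X^2,
\]
and define
\begin{equation}\label{data}
\begin{gathered}
Y=I(X^2)+V_h=I(\wick)+V,\qquad W=2I(XY),\\
Z=I(Y^2+2X\circ W),\qquad R(t)f=X(t)\circ I_1(X\succ f)(t).
\end{gathered}
\end{equation}
The two forms of $Y$ agree by \eqref{meanzero}. The random operator $R(t)$ acts on time independent vector fields $f$ on $\mathbb T$. Let $\cP^\gamma$ be the space of functions on $[-1,1]\times\mathbb T$ which are $\gamma$-H\"older continuous for the distance $|t-s|^{1/2}+|x-y|$. For $\bX=(X,Y,W,Z,R)$, put
\[
\norm\bX=\sup_{|t|\le1}\Big(\norm{X(t)}_{-1/2-\ka}+\norm{Y(t)}_{-\ka}+\norm{R(t)}_{\cC^\ka\to\cC^{-\ka}}\Big)+\norm W_{\cP^{2/5}}+\norm Z_{\cP^{3/5}}.
\]

\begin{prop}\label{propX}
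Let $\bX_\e$ be the data built from $(\rho_\e,h)$. There is a stationary process $\bX^b$, continuous in time and depending on $(\rho,h)$ only through $b=h+g_\rho$, with the following property. For every small $\ka>0$ there is $\theta>0$ such that $\E\norm{\bX_\e-\bX^b}^p\le C_p\,\e^{\theta p}$ for all $1\le p<\infty$.
\end{prop}

\subsection{Conventions and Gaussian estimates}
All fields in this section are stationary in time. A field without a time argument is evaluated at a fixed time. For a random variable $\alpha$ and a number $\beta$, we write
\[
\alpha\lea\beta\qquad\text{if}\qquad\norm\alpha_{L^p(\PP)}\le C_{p,\ka}\,\e^{-\ka}\beta\quad\text{for all }p<\infty,\ \ka>0 .
\]
We call $F$ \emph{stable} in a normed space if $\norm F+\norm{\tilde F}\lea1$ and $\norm{\de F}\lea\e^\theta$ for some $\theta>0$. Bounded multilinear maps preserve stability. By \eqref{Schauder}, Minkowski's inequality and Kolmogorov's criterion,
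\begin{equation}\label{IF}
\norm F_{-\beta}\lea1\quad\Longrightarrow\quad\norm{IF}_{\cP^\gamma}\lea1\qquad(\beta,\gamma>0,\ \beta+\gamma<1).
\end{equation}

We use two standard facts on Wiener chaos, see \cite{Ja}. First, all $L^p(\PP)$ norms, $p<\infty$, are equivalent on polynomials in $\xi$ of bounded degree. Second, by Wick's theorem, an expression multilinear in $X$ is a sum over the partial pairings of its factors $X$, where the two factors of one $\wick$ are never paired with each other. A term with $k$ unpaired factors is a $k$-fold Wiener integral. Its $L^2(\PP)$ norm is at most $\sqrt{k!}$ times the $L^2$ norm of its unsymmetrized kernel.

The latter norm equals the $L^2(\PP)$ norm of the \emph{decoupled term}, which is formed as follows. Let $X_0,X_1,\ldots$ be copies of $X$ built from independent noises. Replace each unpaired factor by its own copy, and both members of each pair by one further copy. Then take the expectation in the copies used for the pairs. For an upper bound, this last expectation may be omitted, by Jensen's inequality. We write $Y_{ij}=I(X_iX_j)$.

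\begin{lem}\label{lemUp}
If $\Delta_jF(x)\lea2^{-js}$ uniformly in $j$ and $x$, then $\norm F_{s-\ka}\lea1$. If the same holds for $\tilde F$, and $\bka{\de F,\ph}\lea\e^\theta\norm\ph_{C^1}$ for all smooth $\ph$, then $F$ is stable in $\cC^{s-\ka}$.
\end{lem}

\begin{proof}
Use Bernstein's inequality $\norm{\Delta_jF}_{L^\infty}\lec2^{3j/p}\norm{\Delta_jF}_{L^p}$ with large $p$, and sum in $j$. For $\de F$, first take a geometric mean of the bounds $2^{-js}$ and $2^{4j}\e^\theta$ of $\Delta_j\de F(x)$.
\end{proof}

\begin{lem}\label{lemX}
For deterministic $f$, and uniformly in $\e$,
\begin{equation}\label{var}
\norm{\bka{X,f}}_{L^2(\PP)}\lec\norm f_{H^{-1}}\lec\norm f_{L^{6/5}},\qquad\norm{\bka{X_1X_2,f}}_{L^2(\PP)}\lec\norm f_{L^2}.
\end{equation}
The field $X$ is stable in $\cC^{-1/2-\ka}$, and
\begin{gather}
\bka{\de(\wick),f}\lea\e^\theta\norm f_{H^1(\Om)},\label{dwick}\\
\norm X_{\cP^{3/4}}+\norm{I(X^2)}_{\cP^{3/4}}+\norm{Y_{12}}_{\cP^{3/4}}\lea\e^{-3},\label{crude}\\
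\norm Y_{L^\infty}+\norm{Y_{12}}_{L^\infty}\lea1 .\label{Ybd}
\end{gather}
\end{lem}

\begin{proof}
The variance of $\bka{X,f}$ is $\int_0^\infty\norm{\check\rho_\e*G_sf}_{L^2}^2ds\lec\norm{\bA^{-1/2}\bP f}_{L^2}^2\lec\norm f_{H^{-1}}^2$. By \eqref{cov} and \eqref{kernel}, $\norm{C_0(x,\cdot)}_{L^2}\lec\int_0^\infty s^{-3/4}e^{-cs}ds\lec1$. So Schur's test gives
\[
\iint|f(x)||f(y)||C_0(x,y)|^2\,dx\,dy\lec\norm f_{L^2}^2 .
\]
This proves \eqref{var}.

The variance of $\bka{\de X,f}$ is $\lec\e^2\int_0^\infty\norm{\nb G_sf}_{L^2}^2ds\lec\e^2\norm f_{L^2}^2$. The kernel of $\Delta_j$ has $L^{6/5}$ norm $\lec2^{j/2}$. Thus $X$ is stable by Lemma \ref{lemUp}. The decoupled form of $\de(\wick)$ is $(\de X_1)X_2+\tilde X_1\,\de X_2$. Condition on the factor carrying $\de$, and use \eqref{var} and \eqref{Hminus}. This gives \eqref{dwick}.

By $\norm{\check\rho_\e*f}_{L^2}\lec\e^{-3/2}\norm f_{L^1}$ and \eqref{kernel} with $q=1$,
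\[
\E|X(t,x)-X(s,y)|^2\lec\e^{-3}\big(|t-s|+|x-y|^2\big)^{9/10}.
\]
Kolmogorov's criterion and \eqref{IF} give \eqref{crude}. Finally, by \eqref{C1},
\[
\E|Y_{12}(x)|^2\lec\int_0^\infty\!\!\int_0^\infty\frac{e^{-c(t+s)}\,ds\,dt}{(ts)^{1/2+\ka}(|t-s|+\e^2)}\lec\e^{-8\ka}.
\]
Hence $Y_{12}$ and $I(\wick)$ have $L^p(\Om)$ norms $\lea1$ for every $p<\infty$. Interpolating with \eqref{crude} for large $p$ gives the same in $L^\infty$. Now \eqref{Ybd} follows from Proposition \ref{propV}(a).
\end{proof}

\subsection{Estimates of the contractions}
For $F$ independent of $X_0$, let $\cM_\tau F$ be the expectation of $X_0\,I_\tau(X_0F)$ in $X_0$ only, and let $\cM=\cM_\infty$. Then
\begin{equation}\label{Mdef}
\bka{\cM_\tau F(0),\ph}=\int_0^\tau\bka{F(-t),M_t\ph}\,dt,\qquad M_t\ph(y)=\int_\Om\ph(x)\,C_t(x,y)K_t(x,y)\,dx .
\end{equation}

\begin{lem}[One contraction]\label{lemM}
For $1\le p\le\infty$,
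\begin{equation}\label{M1}
\norm{M_t\ph}_{L^p}\lec(t+\e^2)^{-1/2}\,t^{-1/2-\ka}e^{-ct}\norm\ph_{L^p}.
\end{equation}
For $0<t\le1$,
\begin{equation}\label{M2}
\norm{M_t\ph}_{L^{6/5}}\lec t^{-4/5}\norm\ph_{C^1(\overline\Om)}.
\end{equation}
\end{lem}

\begin{proof}
Schur's test and \eqref{C1} give \eqref{M1}. For \eqref{M2}, let $\norm\ph_{C^1}\le1$ and extend $\ph$ to $\R^3$ with bounded $C^1$ norm. We first estimate the $L^1(\Om)$ norm. By \eqref{C2}, replacing $C_t$ by $\bar C_t$ costs $O(t^{-3/4-\ka})$, since $d^{-1/2}\in L^1(\Om)$. By \eqref{Kdiff}, replacing $K_t$ by $\bar K_t$ and integrating over $x\in\R^3$ costs $O(t^{-1/2-\ka})$. The product $\bar C_t\bar K_t$ is odd. So what remains is
\[
\Big|\int_{\R^3}(\ph(x)-\ph(y))\,(\bar C_t\bar K_t)(x-y)\,dx\Big|\lec t^{-1/2}\int_{\R^3}\frac{\min(|x|,1)}{(|x|^2+t)^2}\,dx\lec t^{-1/2-\ka}.
\]
Thus $\norm{M_t\ph}_{L^1}\lec t^{-3/4-\ka}$, while $\norm{M_t\ph}_{L^\infty}\lec t^{-1-\ka}$. Interpolation gives $t^{-19/24-\ka}$ in $L^{6/5}$, and $19/24<4/5$.
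\end{proof}

\begin{lem}[Two contractions]\label{lemE}
Let $\e^2\le\tau\le1/2$, $\norm\ph_{L^\infty}\le1$ and $\int_\Om\ph=0$. Then
\[
|\E\bka{Y_{12}\,I_\tau(X_1X_2),\ph}|+|\E\bka{X_1\,I_\tau(X_2Y_{12}),\ph}|\lea\tau^{1/4}.
\]
\end{lem}

\begin{proof}
Each expectation is $\int_0^\tau\int_0^\infty\bka{\Gamma_{t,s},\ph}\,ds\,dt$, where $\Gamma_{t,s}(x)$ is, respectively,
\[
\iint K_t(x,y)K_s(x,z)\,C_{s-t}(y,z)^2\,dy\,dz,\qquad
\iint K_t(x,y)K_s(y,z)\,C_s(y,z)C_{s+t}(x,z)\,dy\,dz .
\]
Let $r_1,r_2$ be the absolute values of the two time lags in the covariances. Since $(r+\e^2)^{-1/2}\le\e^{-4\ka}r^{-1/2+2\ka}$, we have
\[
|\Gamma_{t,s}|\lec\e^{-8\ka}\,e^{-cs}\,\Psi(t,s),\qquad\Psi(t,s)=(ts)^{-1/2-\ka}(r_1r_2)^{-1/2+2\ka}.
\]
So the range $s\ge1$ contributes $\lea\tau^{1/4}$.

Let $s\le1$. Define $\bar\Gamma_{t,s}$ by the same integral over $\R^3\times\R^3$, with $\bar K$ and $\bar C$ in place of $K$ and $C$. It converges absolutely and does not depend on $x$. Hence $\bka{\bar\Gamma_{t,s},\ph}=0$. We claim that
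\begin{equation}\label{Gam}
\norm{\Gamma_{t,s}-\bar\Gamma_{t,s}}_{L^1(\Om)}\lec\e^{-8\ka}(\tau+s)^{1/4}\,\Psi(t,s).
\end{equation}
First replace the covariances, one at a time. By \eqref{C2}, each error gains a factor $(r_i+\e^2)^{1/4}\lec(\tau+s)^{1/4}$, at the price of a weight $d^{-1/2}$ at one of $x,y,z$. Integrate the other two variables by the $L^1$ bounds of $K$, and the weighted variable last. Next replace $K_s$, and then $K_t$. By \eqref{Kdiff}, these errors gain $s^{1/2}$ and $t^{1/2}$. This proves \eqref{Gam}.

The function $\Psi$ is integrable on $(0,1)^2$: it is homogeneous of degree $-2+2\ka$, and its singularities along $t=0$, $s=0$ and $s=t$ have order less than one. Hence the range $s\le2\tau$ contributes $\lea\tau^{1/4}$. The range $s\ge2\tau$ contributes at most
\[
\e^{-8\ka}\int_0^\tau t^{-1/2-\ka}\,dt\int_{2\tau}^1s^{-5/4+3\ka}\,ds\lec\e^{-8\ka}\tau^{1/4}.\qedhere
\]
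\end{proof}

\subsection{Logarithmic bounds and short time lags}

\begin{lem}\label{lemLog}
The fields $X_1Y_{23}$, $X_1V$, $\cM X_1$ and $XY$ satisfy $\norm F_{-1/2-\ka}\lea1$. Moreover
\begin{equation}\label{log}
\norm{X\circ W}_{L^\infty}+\norm R_{L^\infty\to L^\infty}\lea1 .
\end{equation}
\end{lem}

\begin{proof}
The first three fields are the decoupled terms of $XY$. Test them with a function $\ph$. For the first two, condition on the second factor and use \eqref{var}, \eqref{Ybd} and Proposition \ref{propV}(a). For the third, use \eqref{var}, \eqref{Mdef} and \eqref{M1}. In all cases $\bka{F,\ph}\lea\norm\ph_{L^{6/5}}$, and Lemma \ref{lemUp} applies.

Since $\norm X_{L^\infty}+\norm{XY}_{L^\infty}\lea\e^{-3}$, interpolation gives $\norm X_{-1/2+4\ka}+\norm{XY}_{-1/2+4\ka}\lea\e^{-30\ka}$. By \eqref{Bony} and \eqref{Schauder},
\[
\norm{X\circ K_tF}_{L^\infty}\lec t^{-1+\ka/2}e^{-ct}\norm X_{-1/2-\ka}\norm F_{-1/2+4\ka}.
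\]
Apply this to $F=XY$ and to $F=X\succ f$, and integrate in $t$. As $\ka$ is arbitrary, \eqref{log} follows.
\end{proof}

Let $Y_\tau=I_\tau(\wick)+V_\tau$ be the part of $Y$ with time lags less than $\tau$.

\begin{lem}[Short time lags]\label{lemShort}
Let $\e^2\le\tau\le1/2$, $\norm\ph_{C^1(\overline\Om)}\le1$ and $\norm f_{L^\infty}\le1$, with $\ph$ and $f$ deterministic. Then
\begin{equation}\label{short1}
|\bka{Y_\tau,\ph}|+|\bka{XY_\tau,\ph}|+|\bka{XI_\tau(Xf),\ph}|\lea\tau^{1/6}.
\end{equation}
If also $\int_\Om\ph=0$, then
\begin{equation}\label{short2}
|\bka{YY_\tau,\ph}|+|\bka{XI_\tau(XY),\ph}|\lea\tau^{1/6}.
\end{equation}
\end{lem}

\begin{proof}
Let $F$ and $F^*$ be jointly stationary fields, independent of $X_1$, with $\norm F_{L^\infty}\lea1$ and $\norm{F^*}_{-3/5}\lea1$. They may depend on each other. We first show that each of the following is $\lea\tau^{1/6}$ when tested with $\ph$.
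\begin{itemize}
\item[(i)] $X_1I_\tau F^*$. Condition on $F^*$ and use \eqref{var}. By \eqref{Schauder}, $\norm{I_\tau F^*}_{L^\infty}\lea\int_0^\tau t^{-4/5-\ka}dt$.
\item[(ii)] $F^*I_\tau(X_1F)$. We may take $\ph$ symmetric. The pairing is $\int_0^\tau\bka{(X_1F)(-t),\nb G_t(\ph F^*(0))}\,dt$. Use \eqref{var} and $\norm{\nb G_t(\ph F^*)}_{L^\infty}\lea t^{-4/5-\ka}$.
\item[(iii)] $F^*I_\tau(X_1X_2)$, if $F^*$ is independent of $(X_1,X_2)$. Argue as in (ii), with the second estimate of \eqref{var}.
\item[(iv)] $FI_\tau(X_1F^*)$. The pairing is $\int_0^\tau\bka{(X_1F^*)(-t),\nb G_t(\ph F(0))}\,dt$. By \eqref{var}, \eqref{Hminus} and \eqref{semigroup}, the integrand is $\lea t^{-4/5}$.
\item[(v)] $\cM_\tau F$ and $\cM_\tau X_1$. Use \eqref{Mdef}, \eqref{M2} and \eqref{var}.
\item[(vi)] $FV_\tau$ and $X_1V_\tau$. Use \eqref{Vtau} and \eqref{var}.
\end{itemize}
It remains to list the decoupled terms of each product. We omit numerical factors, and we omit the expectation in $X_0$ where it is not needed. The term $YV_\tau$ is not expanded.
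\[
\begin{array}{l|l}
Y_\tau&I_\tau(X_1X_2)\ \text{(iii)},\quad V_\tau\ \text{(vi)}\\[3pt]
XI_\tau(Xf)&X_2I_\tau(X_1f)\ \text{(ii)},\quad\cM_\tau f\ \text{(v)}\\[3pt]
XY_\tau&X_3I_\tau(X_1X_2)\ \text{(iii)},\quad\cM_\tau X_1\ \text{(v)},\quad X_1V_\tau\ \text{(vi)}\\[3pt]
YY_\tau&YV_\tau\ \text{(vi)},\quad VI_\tau(X_1X_2),\ Y_{34}I_\tau(X_1X_2)\ \text{(iii)},\\
&Y_{02}I_\tau(X_1X_0)\ \text{(iv)},\quad\E[Y_{12}I_\tau(X_1X_2)]\\[3pt]
XI_\tau(XY)&X_1I_\tau(X_2Y_{34}),\ X_1I_\tau(X_2V),\ X_1I_\tau(\cM X_2)\ \text{(i)},\\
&\cM_\tau Y_{23},\ \cM_\tau V\ \text{(v)},\quad X_0I_\tau(X_1Y_{02})\ \text{(ii)},\quad\E[X_1I_\tau(X_2Y_{12})]
\end{array}
\]
The hypotheses on $F$ and $F^*$ hold by Proposition \ref{propV}(a) and Lemmas \ref{lemX} and \ref{lemLog}. The two expectations are those of Lemma \ref{lemE}.
\end{proof}

\subsection{Proof of Proposition \ref{propX}}
We use the following remark five times. Suppose that $F=F_\tau+F^\tau$ for $\e^2\le\tau\le1/2$, and that
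\begin{equation}\label{split}
|\bka{F_\tau,\ph}|+|\bka{\tilde F_\tau,\ph}|\lea\tau^{1/6},\qquad\bka{\de F^\tau,\ph}\lea\e^\theta\tau^{-\nu}.
\end{equation}
Taking $\tau$ to be a small power of $\e$, we get $\bka{\de F,\ph}\lea\e^\theta$ with a smaller $\theta$. In each application, the first bound in \eqref{split} is Lemma \ref{lemShort}.

\emph{Step 1. $Y$ and $W$.} Let $Y^\tau=Y-Y_\tau$. For $k=0,1$ and $x\in\Om$,
\[
\nb^kY^\tau(0,x)=\int_\tau^\infty\bka{\wick(-t)+\mu,\ \nb_y\nb_x^kG_t(x,\cdot)}\,dt .
\]
By \eqref{kernel}, \eqref{var}, \eqref{dwick} and Proposition \ref{propV}(b), this is $\lea\tau^{-\nu}$, and its difference $\de$ is $\lea\e^\theta\tau^{-\nu}$. Since $Y^\tau$ vanishes on $\pd\Om$, Morrey's inequality shows that $\tau^\nu Y^\tau$ is stable in $\cC^{3/4}$, uniformly in $\tau$. By \eqref{split}, \eqref{Ybd} and Lemma \ref{lemUp}, $Y$ is stable in $\cC^{-\ka}$.

By \eqref{Bony}, $\tau^\nu XY^\tau$ is stable in $\cC^{-3/5}$. So \eqref{split} applies to $XY=XY_\tau+XY^\tau$. By Lemmas \ref{lemLog} and \ref{lemUp}, $XY$ is stable in $\cC^{-1/2-\ka}$. By \eqref{IF}, $W$ is stable in $\cP^{2/5}$.

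\emph{Step 2. $Z$.} By Step 1 and \eqref{Schauder}, $\tau^\nu(I-I_\tau)(XY)$ is stable in $\cC^{3/4}$. Hence \eqref{split} applies to $Y^2$ and to $XW$ when $\int_\Om\ph=0$. The paraproducts $X\prec W$ and $X\succ W$ are stable in $\cC^{-3/5}$. By \eqref{pair}, the field $\Xi=Y^2+2X\circ W$ therefore satisfies
\[
\bka{\de\Xi,\ph}\lea\e^\theta\norm\ph_{C^1(\overline\Om)}\qquad\text{if }\int_\Om\ph=0 .
\]
Also $\norm\Xi_{L^\infty}\lea1$ by \eqref{Ybd} and \eqref{log}. By \eqref{meanzero} we may take $\ph=K_t(x,\cdot)$. Thus
\[
\de Z(0,x)\lea\int_0^\infty\min\big(t^{-1/2-\ka},\,\e^\theta t^{-5/2}\big)e^{-ct}\,dt\lec\e^{\theta/5},
\]
uniformly in $x$. By \eqref{IF}, $\norm Z_{\cP^{3/4}}\lea1$. Interpolating between $L^1([-1,1]\times\mathbb T)$ and $\cP^{3/4}$, we find that $Z$ is stable in $\cP^{3/5}$.

\emph{Step 3. $R$.} Let $f$ and $\ph$ be deterministic, with $C^1(\mathbb T)$ norms at most $1$. Then $Xf$ is stable in $\cC^{-3/5}$, and \eqref{split} applies to $XI_1(Xf)$. We have
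\[
Rf=XI_1(Xf)-X\prec I_1(Xf)-X\succ I_1(Xf)-X\circ I_1(X\prec f+X\circ f).
\]
The last three terms are stable in $\cC^{-3/5}$ by \eqref{Bony} and \eqref{Schauder}. Hence $\bka{\de R\,f,\ph}\lea\e^\theta$. Apply this to Fourier modes, and combine it with \eqref{log}. We get
\[
\norm{\Delta_i\,\de R\,\Delta_j}_{L^\infty\to L^\infty}\lea\min\big(1,\,2^{4(i+j)}\e^\theta\big)\le2^{\ka(i+j)/2}\e^{\theta\ka/8}.
\]
Summing with the weights $2^{-\ka(i+j)}$ shows that $R$ is stable as an operator from $\cC^\ka$ to $\cC^{-\ka}$.

\emph{Step 4. Conclusion.} By \eqref{crude}, each of $X$, $Y$ and $R$ is H\"older continuous in time in its space, with a constant $\lea\e^{-\nu}$. So, up to an error $\lea\e$, the supremum over $|t|\le1$ is a maximum over $\e^{-\nu}$ times. In $L^p(\PP)$ this maximum costs a factor $\e^{-\nu/p}$, which is harmless for large $p$. We have proved
\begin{equation}\label{Cauchy}
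\norm{\bX_\e-\tilde\bX_\e}\lea\e^\theta\qquad\text{whenever \eqref{same} holds}.
\end{equation}
Choose $\tilde\rho=\rho_\la$ and $\tilde h=h$, with $1/2\le\la\le1$. Then \eqref{same} holds and $\tilde\bX_\e=\bX_{\la\e}$. Summing over dyadic scales, we see that $\bX_\e$ converges in every $L^p(\PP)$ at a power rate. By \eqref{Cauchy} again, the limit depends only on $h+g_\rho$. By stationarity the convergence holds on every bounded time interval.\qed

\section{Local solutions of the Navier-Stokes equations}\label{S6}

In this section we solve the equation for given data $\bX$, and then prove the two theorems.

\subsection{The fixed point problem}
Let $JF(t)=\int_0^tK_{t-s}F(s)\,ds$, so that $JF(t)=IF(t)-G_tIF(0)$. Let $\e>0$ and write
\begin{equation}\label{ansatz}
u=X+Y+w .
\end{equation}
Then \eqref{mild} becomes
\[
w=G_t\big(u_0-X(0)-Y(0)\big)+J\big(2XY+Y^2+2Xw+2Yw+w^2\big).
\]
Put $v_0=u_0-(X+Y+W+Z)(0)$. By \eqref{data}, for $0<t\le1$ this equation is equivalent to the system
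\begin{equation}\label{system}
\begin{aligned}
w&=W+2J(X\succ w)+v,\\
v&=Z+G_tv_0+J\big(2X\prec w+2X\circ v+4Qw+2Yw+w^2\big),
\end{aligned}
\end{equation}
where $Qw=X\circ J(X\succ w)$. With the convention $w(s)=0$ for $s\le0$,
\begin{equation}\label{Qdef}
Qw(t)=R(t)w(t)+\int_{t-1}^tX(t)\circ K_{t-s}\big(X(s)\succ[w(s)-w(t)]\big)\,ds .
\end{equation}
For general data $\bX$ we take \eqref{Qdef} as the definition of $Q$.

Fix $a=(1+\eta)/4$, so that $\eta/2<a<1/2$, and then fix $\ka>0$ small in terms of $\eta$. For $0<T\le1$, let $\cE^\gamma_T$ be the space with norm
\[
\sup_{0<t\le T}t^a\Big(\norm{w(t)}_{L^\infty}+t^{\gamma/2}\norm{w(t)}_\gamma+t^{\gamma/2}\sup_{t/2\le s<t}\frac{\norm{w(t)-w(s)}_{L^\infty}}{(t-s)^{\gamma/2}}\Big).
\]

\begin{prop}\label{propFP}
There are a constant $C_0$ and a nonincreasing function $T(M)\in(0,1]$ of $M\ge1$ with the following property. If $\norm{u_0}_{-\eta}+\norm\bX\le M$ and $T=T(M)$, then \eqref{system} has a unique solution $(w,v)$ in the closed ball of radius $C_0M$ of $\cE_T^{2/5}\times\cE_T^{3/5}$. The solution is a Lipschitz function of $(u_0,\bX)$, with a constant depending on $M$.
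\end{prop}

\begin{proof}
By \eqref{Schauder}, $\norm{G_tv_0}_{\cE_T^{3/5}}\lec\norm{v_0}_{-\eta}$. Next let $\beta>0$, $0\le\sigma<1$ and $\beta+\gamma+2\ka<1$. The cases $m=0,1$ of \eqref{Schauder} give
\[
\norm{(K_{t+r}-K_t)F}_{L^\infty}\lec r^{\gamma/2}\,t^{-\frac{1+\beta+\gamma}2-\ka}\norm F_{-\beta}.
\]
Integrating this and \eqref{Schauder} in time, we get
\begin{equation}\label{Jest}
\norm{JF}_{\cE^\gamma_T}\lec T^{\,a-\sigma+\frac{1-\beta}2-\ka}\sup_{0<t\le T}t^\sigma\norm{F(t)}_{-\beta},
\end{equation}
provided that the exponent of $T$ is positive.

Let $(w,v)$ be bounded in $\cE_T^{2/5}\times\cE_T^{3/5}$. By \eqref{Bony} and \eqref{Schauder}, the integrand in \eqref{Qdef} has $L^\infty$ norm $\lec M^2(t-s)^{-1-2\ka}\norm{w(s)-w(t)}_{L^\infty}$. Use the H\"older bound of $w$ for $s\ge t/2$ and its sup bound for $s<t/2$. The integral is then $O(t^{-a-2\ka})$. The remaining products are estimated by \eqref{Bony} and by the norm of $R$. Thus \eqref{Jest} applies with the following exponents:
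\[
\begin{array}{c|ccccc}
F&X\succ w&X\prec w&X\circ v&Qw,\ Yw&w^2\\ \hline
\beta&1/2+\ka&1/10+\ka&\ka&\ka&\ka\\
\sigma&a&a+1/5&a+3/10&a+1/5&2a\\
\gamma&2/5&3/5&3/5&3/5&3/5
\end{array}
\]
In every column $\sigma<1$, $\beta+\gamma+2\ka<1$, and the exponent of $T$ is positive.

Define $(w,v)\mapsto(w^*,v^*)$ by letting $v^*$ be the right side of the second equation of \eqref{system}, and $w^*=W+2J(X\succ w)+v^*$. The part of this map that does not depend on $(w,v)$ has norm at most $C_0M/2$. The rest is a sum of bounded multilinear expressions in $(w,v,\bX)$. On the ball of radius $C_0M$, its size and its Lipschitz constant are at most $C(M)T^\theta$. The contraction principle gives all the claims.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Proposition \ref{propFP} repeatedly to the data $\bX^b$. Let $s_0=0$ and $u^b(s_0)=u_0$. Given $s_k$ and $u^b(s_k)$, put
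\[
M_k=1+\norm{u^b(s_k)}_{-\eta}+\norm{\bX^b(s_k+\cdot)}.
\]
Solve \eqref{system} with initial time $s_k$, and define $u^b$ on $(s_k,s_k+T(M_k)]$ by \eqref{ansatz}. Its values lie in $\cC^{-1/2-\ka}\subset\cC^{-\eta}$. Let $s_{k+1}=s_k+T(M_k)/2$ and $T^b=\lim_ks_k$.

For $\e>0$, a solution of \eqref{system} with data $\bX_\e$ gives a solution of \eqref{mild} in the uniqueness class, and hence gives $u_\e$. The same is true with initial time $s_k$. Fix $k$, and suppose that $\bX_\e$ is sufficiently close to $\bX^b$ on $[-1,s_k+1]$. By induction and the Lipschitz dependence in Proposition \ref{propFP}, $u_\e$ exists on the first $k+1$ intervals. On compact subsets of each of them, $\norm{w_\e-w}_{L^\infty}$ is at most a finite random constant times the distance of the data.

By Proposition \ref{propX}, the data converge almost surely along $\e=2^{-j}$. So the pieces of $u^b$ agree where they overlap, being limits of the same sequence. If $t_1<T^b$, then $[t_0,t_1]$ is covered by finitely many of the open intervals $(s_k,s_k+T(M_k))$ with $s_k<t_1$. Since
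\[
u_\e-u^b=(X_\e-X^b)+(Y_\e-Y^b)+(w_\e-w),
\]
Proposition \ref{propX} and Chebyshev's inequality give \eqref{conv}. Here the convergence of $X_\e$ holds in $\cC^{-1/2-\ka}$ for every $\ka>0$. The construction uses only $u_0$ and $\bX^b$, so it is independent of $\rho$. This proves (a).

If $T^b<\infty$, then $T(M_k)\to0$, and so $M_k\to\infty$. The data are bounded on bounded intervals. Hence $\norm{u^b(s_k)}_{-\eta}\to\infty$, which is (b).

For (c), note that for small $t$ we have $u^b=X^b+Y^b+W^b+Z^b+G_tv_0+JF$, with $F\in L^1(0,T;\cC^{-3/5})$. The field $\psi$ lies in the domain of every power of $\bA$, so $G_t\psi\to\psi$ in $C^2(\overline\Om)$. By \eqref{pair}, $\bka{JF(t),\psi}\to0$ and $\bka{G_tv_0,\psi}\to\bka{v_0,\psi}$. The data are continuous in time, and (c) follows from the definition of $v_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{propX}, we may compute $\bX^b$ with a radial mollifier and $h=b$. Write
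\[
u^b=X^b+(Y^b-\E Y^b)+(\E Y^b+w).
\]
The field $\E Y^b$ is the limit of $V$. By Proposition \ref{propV}(c), $\E Y^b-V_b$ is continuous on $\mathbb T$. So is $w(t)$. Both vanish outside $\overline\Om$, and hence on $\pd\Om$. Thus $\E Y^b+w(t)$ is continuous on $\overline\Om$ with boundary value $b$, and it produces the stated limit.

It remains to show that the first two terms do not contribute. Let $f_\la=\la^{-1}\chi(d/\la)\phi$. We have $\norm{f_\la}_{L^2}\lec\la^{-1/2}$ and, by Hardy's inequality, $\norm{f_\la}_{H^{-1}}\lec\norm{d\,f_\la}_{L^2}\lec\la^{1/2}$. Therefore
\[
\norm{\nb G_sf_\la}_{L^2}\lec e^{-cs}\min\big(s^{-1}\la^{1/2},\,s^{-1/2}\la^{-1/2}\big)\le e^{-cs}s^{-7/8}\la^{1/4}.
\]
By \eqref{var}, uniformly in $\e$,
\[
\norm{\bka{X,f_\la}}_{L^2(\PP)}+\norm{\bka{I(\wick),f_\la}}_{L^2(\PP)}\lec\la^{1/2}+\int_0^\infty\norm{\nb G_sf_\la}_{L^2}\,ds\lec\la^{1/4}.
\]
Letting $\e\to0$ gives the same bound for $X^b$ and $Y^b-\E Y^b$. Now let $\la\to0_+$.
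\end{proof}

\end{document}
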